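# Stochasticity Gaps and Contention Resolution under Two Matroid Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much of the value of a linear program survives when its fractional variables are replaced by independent random events. For bipartite matching, Brubach, Grammel, Ma and Srinivasan showed that this *stochasticity gap* can be as low as 0.544. We consider the intersection of two arbitrary matroids, where the same quantity is the correlation gap, or equivalently the best guarantee of a contention resolution scheme. We prove that it is at least 1/2 for every pair of matroids and all nonnegative weights. To our knowledge, no bound above 0.432 was known. We also determine the optimal guarantee of *monotone* schemes for two matroids. It equals $\mathbb E[1/(1+\max\{N_1,N_2\})]\approx0.476$, where $N_1,N_2$ are independent Poisson variables of mean 1. We obtain the corresponding optimal constant for every load and every capacity, and we give three negative results that delimit these theorems.

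## 1. Introduction

Linear programming relaxations are the standard tool for allocation under uncertainty. A platform that does not know which customers will accept which items replaces each random event by its probability, solves the resulting LP, and uses the solution to decide what to offer. We use this market as a running example. The same step is taken in randomized rounding and in Bayesian mechanism design.

**Description of the stochasticity gap.** The LP satisfies its constraints only on average, so even a planner who sees every outcome may fall short of its value. Brubach et al. (2025) formalized the worst-case ratio as the *stochasticity gap*. Using the random graphs of Karp and Sipser (1981), they showed that for bipartite matching it is at most
$$\gamma=2-2\rho-\rho^2=0.54406\ldots,\qquad\text{where }\rho=e^{-\rho}.$$
The gap limits every guarantee proved against this LP. Our subject is the opposite direction: how much of the LP value is always attainable?

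**Description of matroid constraints and contention resolution.** Each side of a market may have constraints of its own. Items can share stock or category quotas, and customers can share delivery capacity. When these constraints form one matroid on each side, a feasible allocation is a common independent set of two matroids.

A *contention resolution scheme* (CRS) takes the random set of realized elements and keeps a feasible subset, retaining each realized element with probability at least $c$. By duality, the largest possible $c$ is the stochasticity gap. A scheme is *monotone* if additional competitors never help an element. Monotone schemes can be combined with schemes for further constraints, and they apply to submodular objectives (Chekuri et al. 2014).

For one matroid, the optimal constant is $1-1/e$, with or without monotonicity. For two matroids, running two such schemes side by side gives $(1-1/e)^2\approx0.399$. The stronger offline results for bipartite graphs rely on vertex degrees and on the independence of edges at different vertices. General matroids have neither.

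### 1.1. Our Contributions

We give two methods that need no graph structure. Table 1 summarizes the results.

**Table 1. Landscape of offline contention resolution**

| Constraint | Arbitrary schemes | Upper bound | Monotone schemes |
|---|---|---|---|
| One matroid | 0.632 (Chekuri et al. 2014) | 0.632 | 0.632, tight |
| Bipartite matching | 0.509 (Nuti and Vondrák 2023) | 0.544 | 0.476, tight (Bruggmann and Zenklusen 2022) |
| Two matroids | ≤ 0.432 → **0.5** | 0.544 | ≤ 0.432 → **0.476, tight** |

*Note.* Bold entries are proved here. The entry "≤ 0.432" means that we know of no earlier guarantee above $(1-e^{-2})/2$.

#### 1.1.1. Half of the LP value for any two matroids.

We show that the best feasible subset of the realized elements has expected weight at least half of the LP value **(Section 4.1)**. This has two consequences:

1. There is a 1/2-balanced CRS for any two matroids, computable in polynomial time up to an additive $\varepsilon$ **(Section 4.2)**.
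2. Half of the LP value is attainable in markets with patience limits and a matroid on each side, when the allocation is chosen after the responses are seen **(Section 4.3)**.

The proof bounds the LP value using dual prices of a single realization. Those prices can charge an element twice for the same obstruction. We show that this overcharge appears on both sides of one inequality, and that it cancels in expectation.

#### 1.1.2. The optimal monotone scheme.

Bruggmann and Zenklusen (2022) found the optimal monotone CRS for bipartite matchings. We prove that their constant is attainable for every pair of matroids, and we find the optimal constant for every load and capacity **(Section 4.4)**.

The scheme calls a subroutine for each matroid separately. The subroutine gives every element a fractional share whose *distribution* is at least as good as in the worst rank-one instance **(Section 5)**. The classical $1-1/e$ theorem is the corresponding statement about the mean.

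#### 1.1.3. Negative results.

1. The constants of our monotone scheme cannot be improved **(Section 6.1)**.
2. The factor 1/2 fails for three matroids **(Section 6.2)**.
3. For non-bipartite graphs with parallel edges, the gap is strictly below $\gamma$ **(Section 6.3)**.

We do not determine the exact gap for two matroids, which we leave in $[1/2,\gamma]$. We also do not improve the bound 0.509 for the special case of bipartite graphs. All our schemes see the whole realization before selecting.

## 2. Further Related Work

**Correlation gaps.** The correlation gap was introduced by Agrawal et al. (2012) and applied to mechanism design by Yan (2011). Chekuri et al. (2014) proved its equivalence with contention resolution, and composed monotone schemes through a correlation inequality. We use both ideas. Differentiating the expected optimum with respect to the sampling rate goes back, for one matroid, to Calinescu et al. (2007).

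**Matchings.** Guruganesh and Lee (2017) bounded the correlation gap of matchings by distributing dual variables locally. Bruggmann and Zenklusen (2022) proposed designing a CRS through its marginals, giving each edge the smaller of its shares at its two endpoints. Section 4.4 follows that plan. Its new ingredient is the existence of suitable shares in every matroid. Nuti and Vondrák (2023) attain $\gamma$ for simple graphs with vanishing probabilities, and 0.509 for all bipartite graphs. They note that the optimal factors for intersections of matroids are generally unknown.

**Online selection and probing.** The LP with patience constraints is due to Bansal et al. (2012). Online schemes for matroids and their intersections are developed by Feldman et al. (2021), Lee and Singla (2018), Adamczyk and Włodarczyk (2018), and recently MacRury et al. (2026). For matchings, Brubach et al. (2024) obtain $(1-e^{-2})/2$. MacRury et al. (2023) improve on this and show that random-order schemes cannot exceed 1/2.

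**Prices in assignment markets.** Shapley (1962) showed that opposite sides of an assignment market are complements. Leonard (1983) identified extreme dual prices with marginal values. Lemmas 1 and 2 are matroid versions of these facts, and we prove the forms we need. Dütting et al. (2026) recently found an exact fluid representation of the expected optimal matching under Poisson arrivals. Our argument also concerns the expected offline optimum, but does not use that representation.

## 3. Problem Definition and Notation

Let $M_1,M_2$ be matroids on a finite set $E$. Matroid $M_i$ has independent sets $\mathcal I_i$, rank function $r_i$, and polytope $P_i=\operatorname{conv}\{\mathbf 1_J:J\in\mathcal I_i\}$. Write $P=P_1\cap P_2$.

For $x\in[0,1]^E$, the random set $R(x)$ contains each element $e$ independently with probability $x_e$. We delete elements with $x_e=0$. Since $x$ will always lie in a multiple of $P$, neither matroid then has loops. Given weights $w\ge0$, define
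$$\nu(S)=\max\{w(J):J\subseteq S,\ J\in\mathcal I_1\cap\mathcal I_2\}.$$
The *stochasticity gap* for two matroids is the infimum of $\mathbb E[\nu(R(x))]/(w\cdot x)$ over all instances with $x\in P$ and $w\cdot x>0$.

A CRS for $x$ is a randomized map $\pi$ that sends each $S\subseteq E$ to a feasible subset $\pi(S)\subseteq S$.

- It is *$c$-balanced* if $\Pr[e\in\pi(R(x))]\ge cx_e$ for all $e$.
- It is *monotone* if $\Pr[e\in\pi(S)]\ge\Pr[e\in\pi(T)]$ whenever $e\in S\subseteq T$.

We write $\vee$ and $\wedge$ for coordinatewise maximum and minimum, and $z^+=\max\{z,0\}$. A function $L$ on a lattice of vectors is *submodular* if $L(a\vee a')+L(a\wedge a')\le L(a)+L(a')$. For $a\in\mathbb R_+^E$, the greedy algorithm gives
$$h_i(a):=\max_{y\in P_i}a\cdot y=\int_0^\infty r_i(\{e:a_e>\tau\})\,d\tau. \tag{1}$$
Thus $h_i$ is continuous, nondecreasing and submodular.

We use four standard results.

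- **Matroid intersection** (Edmonds 1970, Frank 1981). The polytope $P$ is the convex hull of the common independent sets. For every $w\ge0$,
$$\max_{J\in\mathcal I_1\cap\mathcal I_2}w(J)=\min_{0\le a\le w}\big[h_1(a)+h_2(w-a)\big]. \tag{2}$$
- **Matroid union** (Schrijver 2003, Chapter 42). The unions of $k$ independent sets of $M_i$ form a matroid $M_i^k$, whose polytope is $kP_i\cap[0,1]^E$.
- **Monotone minimizers** (Topkis 1978). Let $L(a,n)$ be submodular on $[0,C]^E\times\mathbb Z_+^E$ and continuous in $a$. Then $\min_aL(a,n)$ is submodular in $n$. The greatest minimizer exists and is nondecreasing in $n$.
- **Harris's inequality** (Harris 1960). Under a product measure, two decreasing events are nonnegatively correlated.

### 3.1. Outline for the Rest of the Paper

Section 4 presents the results for two matroids. The monotone scheme there uses a single-matroid subroutine as a black box, which Section 5 supplies. Section 6 contains the negative results. Deferred proofs are in Appendix A.

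## 4. Algorithms for Two Matroids

### 4.1. Maximum-Weight Selection

Our first algorithm observes the realized set and returns a maximum-weight common independent subset of it.

**Theorem 1.** *For any two matroids, any $x\in P$, any $w\ge0$ and any $b\in[0,1]$,*
$$\mathbb E[\nu(R(bx))]\ \ge\ \frac{b}{1+b}\,w\cdot x.$$
*In particular, the stochasticity gap for two matroids is at least $1/2$.*

We first bound $w\cdot x$ in terms of one arbitrary set $S$, and then average over $S$.

#### 4.1.1. An upper bound on the LP value from one realization.

Fix $S\subseteq E$ and an element $e\in E$, which need not belong to $S$. Consider the maximum weight of a common independent set $J\subseteq S-e$ under four requirements:

| Value | Additional requirement on $J$ |
|---|---|
| $\nu_e^0$ | none |
| $\nu_e^1$ | $J+e\in\mathcal I_1$ |
| $\nu_e^2$ | $J+e\in\mathcal I_2$ |
| $\nu_e^{12}$ | $J+e\in\mathcal I_1\cap\mathcal I_2$ |

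Define the *surplus* and the *overlap* of $e$ by
$$g_e=w_e+\nu_e^{12}-\nu_e^0,\qquad \sigma_e=\nu_e^0+\nu_e^{12}-\nu_e^1-\nu_e^2.$$
The overlap is the cost of making room for $e$ in each matroid separately, minus the cost of doing so in both at once. Both $g_e$ and $\sigma_e$ depend only on $S-e$. Moreover,
$$\nu(S+e)-\nu(S-e)=g_e^+. \tag{3}$$

**Example 1.** Let $e$ and $f$ be parallel edges of weight 1 in a bipartite graph, and let $S=\{f\}$. Freeing either endpoint of $e$ costs 1, and freeing both also costs 1. Hence $g_e=0$ and $\sigma_e=1$.

The matroid structure enters through two lemmas, proved in Appendix A.

**Lemma 1.** *For all $S$ and $e$, we have $\sigma_e\ge0$.*

**Lemma 2.** *Let $I\subseteq S$ attain $\nu(S)$. For $i\in\{1,2\}$ and every $x\in P_i$,*
$$\sum_{e\in E}x_e\big(\nu(S)-\nu_e^i\big)\ \le\ \sum_{e\in I}\big(\nu(S)-\nu_e^i\big).$$

Together they give the main inequality.

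**Lemma 3.** *For every $S\subseteq E$ and every $x\in P$,*
$$w\cdot x\ \le\ \nu(S)+\sum_e\big(x_e+\mathbb 1[e\in S]\big)g_e^+-\sum_e\big(x_e-\mathbb 1[e\in S]\big)\sigma_e. \tag{4}$$

*Proof.* Let $d_e=2\nu(S)-\nu_e^1-\nu_e^2$. By (3), $\nu(S)=\nu_e^0+\mathbb 1[e\in S]\,g_e^+$. Substituting the definitions gives
$$d_e=w_e-g_e+\sigma_e+2\cdot\mathbb 1[e\in S]\,g_e^+.$$
Hence $d_e\ge w_e-g_e^++\sigma_e$ for every $e$.

If $e\in I$, then $\nu(S)=w_e+\nu_e^{12}\ge\nu_e^0$. So $g_e\ge0$ and $d_e=w_e+g_e^++\sigma_e$.

Adding the two inequalities of Lemma 2 gives $\sum_ex_ed_e\le\sum_{e\in I}d_e$. Therefore
$$\sum_ex_e(w_e-g_e^++\sigma_e)\ \le\ \nu(S)+\sum_{e\in I}(g_e^++\sigma_e)\ \le\ \nu(S)+\sum_{e\in S}(g_e^++\sigma_e),$$
where the last step uses Lemma 1. Rearranging gives (4). ∎

#### 4.1.2. Proof of the factor 1/2.

*Proof of Theorem 1.* Let $f(b)=\mathbb E[\nu(R(bx))]$. This is a polynomial in $b$ with $f(0)=0$. Take $S=R(bx)$. The expectation is multilinear in the inclusion probabilities, so (3) gives
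$$f'(b)=\sum_ex_e\,\mathbb E[g_e^+].$$
The event $e\in S$ has probability $bx_e$ and is independent of $(g_e,\sigma_e)$. Taking expectations in (4) yields
$$w\cdot x\ \le\ f(b)+(1+b)f'(b)-(1-b)\sum_ex_e\,\mathbb E[\sigma_e].$$
For $b\le1$, Lemma 1 lets us drop the last term. Thus the derivative of $(1+b)f(b)$ is at least $w\cdot x$ on $[0,1]$. Integrating from 0 to $b$ proves the theorem. ∎

### 4.2. Contention Resolution

Mixing maximum-weight selections over different weight vectors gives a guarantee for each element.

**Corollary 1.** *Let $0<b\le1$ and $x\in bP$. Then $x$ has a $\frac1{1+b}$-balanced CRS. Given independence oracles, a $(\frac1{1+b}-\varepsilon)$-balanced CRS can be run in time polynomial in the input size and $1/\varepsilon$.*

### 4.3. Markets with Patience

Let $U$ be a set of items and $V$ a set of customers. Customer $v$ can be offered at most $\theta_v\in\mathbb Z_+$ items. She accepts item $u$ with probability $p_{uv}$, independently across pairs, and matching the pair earns $w_{uv}\ge0$. A matching is feasible if its items are independent in a matroid $M_U$ and its customers are independent in a matroid $M_V$.

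Writing $P_U,P_V$ for the two matroid polytopes, the standard relaxation is
$$\mathrm{LP}=\max\sum_{u,v}w_{uv}p_{uv}y_{uv}$$
subject to
$$\Big(\sum_vp_{uv}y_{uv}\Big)_{u\in U}\in P_U,\qquad \Big(\sum_up_{uv}y_{uv}\Big)_{v\in V}\in P_V,\qquad \sum_uy_{uv}\le\theta_v\ \ \forall v,\qquad 0\le y\le1.$$
With free matroids, these are the constraints of the LP whose gap is studied by Brubach et al. (2025).

**Corollary 2.** *One can non-adaptively offer each customer $v$ at most $\theta_v$ items so that the best feasible matching among the accepted offers has expected weight at least $\mathrm{LP}/2$.*

Both corollaries are proved in Appendix A.

### 4.4. The Optimal Monotone Scheme

We now allow a *load* $\lambda>0$ and an integer *capacity* $k\ge1$. The input is $x\in\lambda P\cap[0,1]^E$, and the output must be independent in both $M_1^k$ and $M_2^k$. In a bipartite graph, this means that each vertex has expected degree at most $\lambda$ and may be used $k$ times. The basic case is $k=\lambda=1$.

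Let $N_1,N_2$ be independent Poisson variables of mean $\lambda$, and define
$$\beta(k,\lambda)=\mathbb E\Big[\min\Big\{1,\ \frac{k}{1+\max\{N_1,N_2\}}\Big\}\Big].$$
In particular, $\beta(1,1)=0.4762\ldots$.

**Theorem 2.** *For any two matroids and any $x\in\lambda P\cap[0,1]^E$, there is a monotone $\beta(k,\lambda)$-balanced CRS whose output is independent in $M_1^k$ and $M_2^k$. For every $k$ and $\lambda$, this constant is optimal.*

The scheme uses the following subroutine. For a matroid with polytope $Q$, a *share rule* is a family of nonincreasing functions $s_e:2^{E-e}\to[0,1]$ such that
$$\big(\mathbb 1[e\in S]\,s_e(S-e)\big)_{e\in E}\in kQ\qquad\text{for all }S\subseteq E. \tag{5}$$
Let $T=\min\{1,k/(1+N)\}$, where $N$ is Poisson with mean $\lambda$. We call the rule *fair* for $x$ if
$$\mathbb E\big[\min\{s_e(R(x)-e),c\}\big]\ \ge\ \mathbb E\big[\min\{T,c\}\big]\qquad\text{for all }e\in E,\ c\ge0. \tag{6}$$
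Theorem 3 below shows that fair rules always exist.

> **Algorithm 1.** Fix fair share rules $s^1,s^2$ for $M_1,M_2$. On input $S$:
> 1. Set $y_e=\mathbb 1[e\in S]\min\{s_e^1(S-e),\,s_e^2(S-e)\}$.
> 2. Return a random common independent set of $M_1^k$ and $M_2^k$ with marginals $y$.

*Proof of Theorem 2.* By (5) and downward closure, $y\in kP_1\cap kP_2\cap[0,1]^E$. The union and intersection theorems show that step 2 is possible. The output lies in $S$ because $y$ vanishes outside $S$. The scheme is monotone because both rules are nonincreasing.

Fix $e$, and let $X_i=s_e^i(R(x)-e)$. Conditional on being realized, $e$ is kept with probability $\mathbb E[\min\{X_1,X_2\}]$. The events $\{X_i>\tau\}$ are decreasing, so Harris's inequality gives
$$\mathbb E[\min\{X_1,X_2\}]\ \ge\ \int_0^1\Pr[X_1>\tau]\Pr[X_2>\tau]\,d\tau=\mathbb E[\min\{X_1',X_2'\}],$$
where $X_1',X_2'$ are independent with the laws of $X_1,X_2$.

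Let $T_1,T_2$ be further independent copies of $T$. Apply (6) first conditional on $X_2'$, and then conditional on $T_1$:
$$\mathbb E[\min\{X_1',X_2'\}]\ \ge\ \mathbb E[\min\{T_1,X_2'\}]\ \ge\ \mathbb E[\min\{T_1,T_2\}]=\beta(k,\lambda).$$
Optimality is Proposition 1 in Section 6.1. ∎

## 5. Share Rules for a Single Matroid

Consider a rank-one matroid with many unlikely elements of total mass $\lambda$. Dividing the capacity equally among the realized elements gives each a share distributed approximately as $T$. The next theorem says that every matroid does at least as well.

**Theorem 3.** *For every matroid with polytope $Q$ and every $x\in\lambda Q\cap[0,1]^E$, there is a fair share rule.*

By minimax, it suffices to handle one family of concave utilities at a time. For each $e$, let $\varphi_e:[0,1]\to\mathbb R_+$ be nondecreasing, Lipschitz and strictly concave, with $\varphi_e(0)=0$. Allow $n_e$ copies of each element, and let the copies divide the capacity so as to maximize total utility:
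$$F(n)=\max\Big\{\sum_en_e\varphi_e(z_e):\ z\in[0,1]^E,\ (n_ez_e)_{e\in E}\in kQ\Big\},\qquad n\in\mathbb Z_+^E. \tag{7}$$

**Lemma 4.** *The increment $F(n+\mathbf 1_e)-F(n)$ is nonincreasing in $n$. On $\{n:n_e\ge1\}$, the optimal value of $z_e$ in (7) is unique and nonincreasing in $n$.*

Diminishing returns lets us compare independent elements with elements that arrive in batches. We choose each batch to be an independent set, so that equal division among the batches is feasible.

**Lemma 5.** *We have $\mathbb E[F(\mathbf 1_{R(x)})]\ge\sum_ex_e\,\mathbb E[\varphi_e(T)]$.*

Lemmas 4 and 5 and Theorem 3 are proved in Appendix A.

## 6. Negative Results

### 6.1. Upper Bound for Monotone Schemes

For $k=1$, the following argument is due to Bruggmann and Zenklusen (2022).

**Proposition 1.** *No constant larger than $\beta(k,\lambda)$ is possible in Theorem 2.*

*Proof.* Take the two partition matroids of the complete bipartite graph $K_{n,n}$, with $x_e=\lambda/n$ and $n>\lambda$. Average a monotone $c$-balanced scheme over all relabelings of the two sides. The result is still monotone and $c$-balanced.

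On a star with $d$ edges, symmetry implies that it keeps each edge with probability at most $\min\{1,k/d\}$. By monotonicity, it keeps a realized edge $uv$ with probability at most $\min\{1,k/d_u,k/d_v\}$, where $d_u,d_v$ are the realized degrees.

Conditional on $uv$ being realized, $d_u-1$ and $d_v-1$ are independent $\mathrm{Bin}(n-1,\lambda/n)$ variables. The expectation of this bound therefore tends to $\beta(k,\lambda)$ as $n\to\infty$. ∎

Since $\beta(1,1)<1/2$, the scheme of Corollary 1 cannot in general be made monotone.

### 6.2. Three Matroids

We use the standard integrality-gap example. Let $E=\{000,011,101,110\}$, and let the $i$th partition matroid forbid two elements that agree in coordinate $i$. The vector $x\equiv1/2$ lies in all three polytopes and has total mass 2.

Any two elements agree in some coordinate, so at most one can be selected. The expected optimum is $15/16$, and the ratio is $15/32<1/2$.

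### 6.3. Non-Bipartite Graphs

Our proof of Theorem 1 does not extend to general matchings. Take unit weights, $S=\{ua,av\}$ and $e=uv$. Either endpoint of $e$ can be freed at no cost, but freeing both costs 1. The overlap is $-1$, so the analogue of Lemma 1 fails.

With parallel edges, odd cycles also bring the gap below the Karp–Sipser constant.

**Proposition 2.** *There is a multigraph and a point $x$ in its matching polytope for which the expected maximum matching in $R(x)$ has size less than $0.5435\sum_ex_e$.*

*Proof.* Replace each edge of $K_4$ by $m$ parallel edges, each with $x_e=1/(3m)$. This point is the average of the perfect matchings and has total mass 2.

As $m\to\infty$, each pair of vertices is joined independently with probability $q=1-e^{-1/3}$. The expected maximum matching size is the probability of having an edge plus the probability of having a perfect matching. The three perfect matchings of $K_4$ are disjoint, so the limiting ratio is
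$$\tfrac12\Big[(1-e^{-2})+1-(1-q^2)^3\Big]=0.54343\ldots.\qquad∎$$

Nuti and Vondrák (2023) suggest that $\gamma$ may also be attainable for non-bipartite matchings. Proposition 2 shows that such a statement must exclude parallel edges. It does not address simple graphs.

## Appendix A. Deferred Proofs

**Preparation for Lemmas 1 and 2.** For $a\in\mathbb R_+^E$, consider the levels $\tau\ge0$ at which $\{f:a_f>\tau\}$ spans $e$ in $M_i$. They form an interval, which we write as $[0,t_e^i(a))$. The threshold $t_e^i(a)$ is nondecreasing in $a$ and is at least $a_e$.

The upper level sets of the vector $t^i(a)$ are the spans of the upper level sets of $a$. Hence (1) gives
$$h_i(t^i(a))=h_i(a). \tag{8}$$

Contract $e$ in $M_i$ and keep it in the ground set as a loop. The resulting rank function is
$$r_i(A+e)-1=r_i(A)-\mathbb 1[A\text{ spans }e\text{ in }M_i].$$
By (1), this operation replaces $h_i$ by $h_i-t_e^i$.

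Now fix $S$. For $0\le a\le w\mathbf 1_S$, write
$$\bar a=w\mathbf 1_S-a,\qquad D(a)=h_1(a)+h_2(\bar a).$$
The function $D$ is submodular, because $a\mapsto\bar a$ interchanges $\vee$ and $\wedge$. Applying (2) to the original and the contracted matroids gives
$$\begin{aligned}
\nu(S)&=\min_aD(a), & \nu_e^1&=\min_a\big[D(a)-t_e^1(a)\big],\\
\nu_e^2&=\min_a\big[D(a)-t_e^2(\bar a)\big], & \nu_e^{12}&=\min_a\big[D(a)-t_e^1(a)-t_e^2(\bar a)\big].
\end{aligned} \tag{9}$$

**Proof of Lemma 1.** Since $\sigma_e$ depends only on $S-e$, assume that $e\notin S$. Then $\nu_e^0=\nu(S)$. In (9), let $a$ attain $\nu(S)$ and let $a'$ attain $\nu_e^{12}$. Using $a\vee a'$ to bound $\nu_e^1$ and $a\wedge a'$ to bound $\nu_e^2$, we obtain
$$\begin{aligned}
\nu_e^1+\nu_e^2&\le D(a\vee a')+D(a\wedge a')-t_e^1(a\vee a')-t_e^2(\bar a\vee\bar a')\\
&\le D(a)+D(a')-t_e^1(a')-t_e^2(\bar a')\\
&=\nu_e^0+\nu_e^{12}.
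\end{aligned}$$
The second line uses the submodularity of $D$ and the monotonicity of the thresholds. ∎

**Proof of Lemma 2.** By symmetry, take $i=1$. The minimizers of $D$ form a compact lattice, so there is a greatest minimizer $a^*$. Let $\delta_e=\nu(S)-\nu_e^1\ge0$. We claim that
$$\delta_e=t_e^1(a^*)\qquad\text{for every }e\in E. \tag{10}$$
Substituting $a^*$ into (9) gives $\delta_e\ge t_e^1(a^*)$.

For the reverse inequality, add to $S$ a new element $e'$ of weight $\delta_e$. Make it parallel to $e$ in $M_1$ and a coloop in $M_2$. The enlarged instance has optimal value $\max\{\nu(S),\nu_e^1+\delta_e\}=\nu(S)$.

Take an optimal splitting (2) for the enlarged instance. Let it assign $a$ to the old elements and $\alpha\in[0,\delta_e]$ to $e'$ on the side of $M_1$. Evaluating both terms with (1) gives
$$\nu(S)=D(a)+\big(\alpha-t_e^1(a)\big)^++(\delta_e-\alpha).$$
Since $D(a)\ge\nu(S)$, the vector $a$ minimizes $D$ and the last two terms vanish. Hence $\delta_e=\alpha\le t_e^1(a)\le t_e^1(a^*)$, which proves (10).

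Next,
$$\nu(S)=a^*(I)+\bar a^*(I)\le h_1(a^*)+h_2(\bar a^*)=\nu(S).$$
The inequality holds term by term, so $h_1(a^*)=a^*(I)$. Combining this with (8) and (10), every $x\in P_1$ satisfies
$$x\cdot\delta\ \le\ h_1(\delta)=h_1(a^*)=a^*(I)\ \le\ \delta(I).$$
The last step uses $a_e^*\le t_e^1(a^*)=\delta_e$. ∎

**Proof of Corollary 1.** Given a probability vector $\mu$ on $E$, set $w_e=\mu_e/x_e$. Let $\pi_\mu$ be maximum-weight selection for these weights, with fixed tie-breaking. Write
$$\ell_e(\mu)=\Pr[e\in\pi_\mu(R(x))\mid e\in R(x)].$$
Theorem 1, applied to $x/b\in P$, gives $\sum_e\mu_e\ell_e(\mu)\ge1/(1+b)$. There are finitely many deterministic schemes. By the minimax theorem, some mixture of them is $1/(1+b)$-balanced.

For the computational claim, run multiplicative weights with one expert per element. Given loss vectors $\hat\ell^j\in[0,1]^E$, this method produces vectors $\mu^j$ such that, after $H=O(\varepsilon^{-2}\log(2|E|))$ rounds,
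$$\min_e\frac1H\sum_j\hat\ell_e^j\ \ge\ \frac1H\sum_j\mu^j\cdot\hat\ell^j-\varepsilon$$
(Arora et al. 2012).

Let $\hat\ell_e^j$ be a sample estimate of $\ell_e(\mu^j)$, obtained by forcing $e$ to be present. Each sample needs one weighted matroid intersection. By Hoeffding's inequality, polynomially many samples make all estimates accurate within $\varepsilon$, with probability at least $1-\varepsilon$.

Running $\pi_{\mu^j}$ for a uniformly random $j$ is therefore $(\frac1{1+b}-4\varepsilon)$-balanced. Rescaling $\varepsilon$ completes the proof. ∎

**Proof of Corollary 2.** Let $E=U\times V$. Call a set of pairs independent in $M_1$ if its items are distinct and independent in $M_U$. Define $M_2$ likewise from $M_V$. These are parallel extensions of the given matroids. For an optimal LP solution $y$, the vector $x_{uv}=p_{uv}y_{uv}$ therefore lies in $P$, and $w\cdot x=\mathrm{LP}$.

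For each customer independently, apply dependent rounding (Gandhi et al. 2006) to $(y_{uv})_u$. This gives an offer set $O_v$ of size at most $\lceil\sum_uy_{uv}\rceil\le\theta_v$ such that
$$\Pr[O_v\cap U'=\emptyset]\le\prod_{u\in U'}(1-y_{uv})\qquad\text{for all }U'\subseteq U.$$
Let $A_v\subseteq O_v$ be the accepted offers. Conditioning on the acceptance coins and then averaging gives
$$\Pr[A_v\cap U'=\emptyset]\le\prod_{u\in U'}(1-x_{uv}). \tag{11}$$

Fix the accepted offers of all other customers. Since $v$ is matched at most once, the optimal value has the form
$$c_0+\int_0^\infty\mathbb 1\big[A_v\cap\{u:c_u>\tau\}\ne\emptyset\big]\,d\tau,$$
where $c_0$ is the optimum without $v$, and $c_u$ is the gain from making only the pair $uv$ available to her. By (11), its expectation cannot increase if $A_v$ is replaced by a set with independent coordinates of probabilities $x_{uv}$.

Making this replacement for each customer in turn produces $R(x)$. Theorem 1 then gives the claim. ∎

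**Proof of Lemma 4.** Let $h(a)=\max_{y\in Q}a\cdot y$, and let
$$\psi_e(t)=\max_{z\in[0,1]}\big[\varphi_e(z)-tz\big].$$
Write the constraint in (7) as $n_ez_e\le y_e$ for all $e$, with $y\in kQ$. These inequalities can hold strictly because the matroid has no loops. Lagrangian duality therefore gives
$$F(n)=\min_{a\ge0}L(a,n),\qquad L(a,n)=k\,h(a)+\sum_en_e\psi_e(a_e). \tag{12}$$
Let $C$ be a common Lipschitz constant of the utilities. Then $\psi_e(t)=0$ for $t\ge C$, so the minimum can be restricted to $[0,C]^E$.

The function $h$ is submodular. Each term $n_e\psi_e(a_e)$ is submodular in $(a_e,n_e)$, because $\psi_e$ is nonincreasing. By Topkis's theorem, $F$ is submodular and the greatest minimizer $a(n)\in[0,C]^E$ is nondecreasing in $n$.

By (12), $F$ is also a minimum of affine functions of $n$, so it is concave in each coordinate. Submodularity and coordinatewise concavity give the first claim.

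If $n_e\ge1$, every optimal $z_e$ maximizes $\varphi_e(z)-a_e(n)z$ over $[0,1]$. By strict concavity, this maximizer is unique. It is nonincreasing in $a_e(n)$, and hence in $n$. ∎

**Proof of Lemma 5.** Write $x=\sum_J\lambda_J\mathbf 1_J$, where $J$ ranges over independent sets, $\lambda_J\ge0$ and $\sum_J\lambda_J=\lambda$. For $t\in[0,1]$, define
$$Z_t=\mathbf 1_{R(tx)}+\sum_JN_J(t)\,\mathbf 1_J.$$
Here $N_J(t)$ is Poisson with mean $(1-t)\lambda_J$, and all terms are independent. Let $Z_t^{-e}$ be the same vector with $e$ removed from $R(tx)$.

Since $F$ grows at most linearly, we may differentiate term by term:
$$\frac d{dt}\mathbb E[F(Z_t)]=\sum_ex_e\,\mathbb E\big[F(Z_t^{-e}+\mathbf 1_e)-F(Z_t^{-e})\big]-\sum_J\lambda_J\,\mathbb E\big[F(Z_t+\mathbf 1_J)-F(Z_t)\big].$$
By Lemma 4, the first sum is at least $\sum_ex_e\,\mathbb E[F(Z_t+\mathbf 1_e)-F(Z_t)]$, and the second sum is at most this quantity. Hence $\mathbb E[F(\mathbf 1_{R(x)})]\ge\mathbb E[F(Z_0)]$.

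Put $N_J=N_J(0)$ and $N=\sum_JN_J$, so that $N$ is Poisson with mean $\lambda$. When $N\ge1$, we have $Z_0/N\in Q$. The common share $\min\{1,k/N\}$ is then feasible in (7).

The Poisson identity $\mathbb E[N_J\,\phi(N)]=\lambda_J\,\mathbb E[\phi(N+1)]$ holds for every bounded $\phi$. Reading the summands as zero when $N=0$, we conclude that
$$\mathbb E[F(Z_0)]\ \ge\ \sum_J\sum_{e\in J}\mathbb E\big[N_J\,\varphi_e(\min\{1,k/N\})\big]=\sum_ex_e\,\mathbb E[\varphi_e(T)].\qquad∎$$

**Proof of Theorem 3.** The share rules form a nonempty compact convex set $\mathcal S$ in a finite-dimensional space.

Given utilities as in Section 5, and a set $A\subseteq E-e$, define $s_e(A)$ to be the optimal $z_e$ in (7) at $n=\mathbf 1_{A+e}$. Lemma 4 shows that $s\in\mathcal S$. We also have $F(\mathbf 1_S)=\sum_{e\in S}\varphi_e(s_e(S-e))$. Lemma 5 therefore gives
$$\max_{s\in\mathcal S}\ \sum_ex_e\Big(\mathbb E\big[\varphi_e(s_e(R(x)-e))\big]-\mathbb E[\varphi_e(T)]\Big)\ \ge\ 0. \tag{13}$$
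Inequality (13) remains true when the utilities are concave but not strictly concave. To see this, add $\varepsilon(2z-z^2)$ to each utility and let $\varepsilon\to0$.

Let $c_j=\min\{1,k/j\}$ for $j\ge1$. These are the possible values of $T$. Define
$$A_{e,j}(s)=x_e\Big(\mathbb E\big[\min\{s_e(R(x)-e),c_j\}\big]-\mathbb E\big[\min\{T,c_j\}\big]\Big).$$
Each $A_{e,j}$ is continuous and concave on $\mathcal S$.

Fix $K$ and a probability vector $(\mu_{e,j})_{e\in E,\,j\le K}$. Apply (13) with $\varphi_e(z)=\sum_{j\le K}\mu_{e,j}\min\{z,c_j\}$. This gives a rule $s$ with $\sum_{e,j}\mu_{e,j}A_{e,j}(s)\ge0$. By the minimax theorem, a single rule satisfies $A_{e,j}\ge0$ for all $e$ and all $j\le K$. By compactness, a single rule does so for all $j$.

This rule satisfies (6) at each $c_j$. Between consecutive values of $c_j$, the right side of (6) is affine in $c$ and the left side is concave. Since $c_j\to0$, inequality (6) holds throughout $(0,1]$. Both sides vanish at $c=0$ and are constant for $c\ge1$. Hence the rule is fair. ∎
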